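\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate,1]{label={\rm(\roman*)}}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheo}{Main Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand\CC{\mathbb C}
\newcommand\PP{\mathbb P}
\newcommand\QQ{\mathbb Q}
\newcommand\ZZ{\mathbb Z}
\newcommand\VV{\mathbb V}
\newcommand\Ga{\mathbb G_a}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cI{\mathcal I}
\newcommand\cM{\mathcal M}
\newcommand\cO{\mathcal O}
\newcommand\cP{\mathcal P}
\newcommand\cU{\mathcal U}
\newcommand\cX{\mathcal X}
\newcommand\reg{\mathrm{reg}}
\newcommand\ev{\mathrm{ev}}

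\title{Chevalley's theorem for Lagrangian fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a conjecture of Bernstein and Schwarzman, now a theorem, irreducible complex crystallographic reflection groups have weighted projective spaces as quotients. These quotients are bases of isotrivial Lagrangian fibrations of singular symplectic varieties. We prove that the phenomenon extends to all Lagrangian fibrations of projective symplectic varieties: up to a finite cover, \'etale in codimension one, the base is a product of an abelian variety and weighted projective spaces. For an irreducible symplectic variety with simply connected smooth locus, the base is itself a weighted projective space. This extends Hwang's theorem to singular varieties and singular bases, and it contains the Bernstein--Schwarzman conjecture, with a proof that uses no classification.
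\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Chevalley's theorem on finite reflection groups has a crystallographic counterpart, conjectured by Bernstein and Schwarzman \cite{BS}: if $\Gamma$ is an irreducible complex crystallographic reflection group, then $\CC^n/\Gamma$ is a weighted projective space. For groups of Coxeter type, see \cite{Loo,BS}. Markushevich and Moreau \cite{MM2} settled the first non-Coxeter case of rank $3$, showing that the Jacobian of Klein's quartic has quotient $\PP(1,2,4,7)$. Rains \cite{Ra} then proved the conjecture case by case, partly by computer, and asked for an argument independent of the classification.

A parallel problem concerns the base $B$ of a Lagrangian fibration $f\colon X\to B$. Suppose first that $X$ is an irreducible symplectic manifold. Hwang \cite{Hw} proved that $B\simeq\PP^n$ if $B$ is smooth. The smoothness assumption was removed for fourfolds in \cite{Ou,HX} and recently in all dimensions \cite{OAI}; see also \cite{Liu1}. If $X$ is a \emph{singular} irreducible symplectic variety, then $B$ can be singular \cite{Mat2}, and Schwald \cite{Schw} lists the classification of the possible bases as an open problem. It is known that $B$ is a Fano variety of Picard number one \cite{Mat2,Schw}. It follows from \cite{Liu2} that $B$ has quotient singularities, and for $b_2(X)\geq5$ it is dominated by an abelian variety \cite[Remark~3.6]{Liu1}.

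The two problems are related. Write $\CC^n/\Gamma=A/G$ with $A$ an abelian variety and $G$ finite, and let $\overline A$ be the complex conjugate of $A$. Then $(A\times\overline A)/G\to A/G$ is a Lagrangian fibration. We show that the conclusion of the Bernstein--Schwarzman conjecture is a property of Lagrangian fibrations in general.

\begin{maintheo}[Theorem~\ref{main}]
Let $f\colon X\to B$ be a Lagrangian fibration of a projective symplectic variety. Then
\[
B\simeq (T\times\PP_1\times\dots\times\PP_r)/F,
\]
where $T$ is an abelian variety, the $\PP_i$ are weighted projective spaces, and $F$ is a finite group acting freely in codimension one. If $X$ is irreducible symplectic, then $B\simeq\PP_1/F$. If moreover $X_\reg$ is simply connected, then $B$ is a weighted projective space.
\end{maintheo}

No assumption is made on the singularities of $B$, the singular fibers, the Betti numbers of $X$ or the variation of the fibers. The group $F$ need not act through a torus (Remark~\ref{nontoric}), and there are weights that occur for Lagrangian fibrations but not for crystallographic groups (Remark~\ref{237}).

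The proof starts from the special K\"ahler metric on the locus of smooth fibers \cite{Fr}. This metric is semipositively curved, but singular along the discriminant. The main point is that its Lelong numbers are \emph{strictly less than one}, because curves have finite area. According to a principle of Demailly \cite{Dem}, the positivity lost along a singular set is bounded by the Lelong number times the negativity of the tangent bundle. Applied to the tangent bundle itself, this principle bounds the negativity by a proper fraction of itself. Hence the tangent bundle of the orbifold $B$ is nef.

The rest is Mori theory \cite{Mo} with teardrops, that is, rational curves with one orbifold point. Li and Zhou \cite{LZ} used these curves to show that an orbifold with \emph{ample} tangent bundle is a finite quotient of a weighted projective space. We use their existence theorem, and the proof of Theorem~\ref{core} is modeled on their argument. Ampleness is not available to us. We replace it with a monodromy argument: a trivial summand of the tangent bundle along one teardrop would produce invariant cycles along all nearby teardrops. Besides \cite{LZ}, the only recent result on which the Main Theorem depends is Liu's theorem, stated as Theorem~\ref{liu}. It serves only to show that $B$ is an orbifold.

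In Section~\ref{sec:metric} we introduce the base orbifold and estimate its metric. Nefness is proved in Section~\ref{sec:nef}. Section~\ref{sec:tear} treats the monodromy along minimal teardrops, and Section~\ref{sec:core} identifies the simply connected Fano bases of Picard number one. In Section~\ref{sec:general} we deduce the Bernstein--Schwarzman conjecture and then the Main Theorem. Section~\ref{sec:examples} contains examples and a question.

\section{The base orbifold and its Hodge metric}\label{sec:metric}

We work over $\CC$. A \emph{quasi-\'etale cover} is a finite surjective morphism of normal varieties which is \'etale in codimension one. A \emph{symplectic variety} is a normal projective variety $X$ of dimension $2n$ with a holomorphic symplectic form $\sigma$ on $X_\reg$ that extends holomorphically to a resolution. Quasi-\'etale covers of $X$, and quotients of $X$ by finite groups preserving $\sigma$, are again symplectic \cite{Bea1}. We call $X$ \emph{irreducible symplectic} if $\sigma$ generates the algebra of reflexive forms on every quasi-\'etale cover; in \cite{Schw} such varieties are called primitive. A \emph{Lagrangian fibration} is a surjective morphism $f\colon X\to B$ onto a normal projective variety, with connected fibers, whose general fiber is Lagrangian.

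\begin{theorem}[{\cite{Mat2}, \cite[Theorems 3 and 4, Section 2.6]{Schw}}]\label{basic}
Every component of every fiber of $f$ has dimension $n$ and meets $X_\reg$. The general fiber is an abelian variety contained in $X_\reg$. If $X$ is irreducible symplectic, then $B$ is Fano and $\rho(B)=1$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.3]{Liu2}}]\label{liu}
A normal complex space which is locally the image of a connected complex manifold under a finite surjective holomorphic map has quotient singularities.
\end{theorem}

For $b\in B$, pick $x\in f^{-1}(b)\cap X_\reg$. A general germ of an $n$-dimensional submanifold at $x$ maps finitely onto $(B,b)$. Thus $B$ has quotient singularities. Let $\cB$ be its canonical stack \cite[Proposition~2.8]{Vi}. This is a smooth Deligne--Mumford stack with coarse space $B$, and $\cB\to B$ is an isomorphism over $B_\reg$. A \emph{chart} is an open set $U\subset\CC^n$ with an \'etale map to $\cB$.

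For a chart $U$, let $X_U$ be the normalization of $X\times_BU$. Since $f$ is equidimensional, $X_U\to X$ is \'etale in codimension one. The spaces $X_U$ define a representable projective morphism $\cX\to\cB$, also denoted by $f$. For the same reason, a quasi-\'etale cover $B'\to B$ induces a quasi-\'etale cover $X'\to X$ with a Lagrangian fibration $X'\to B'$.

Fix a very ample line bundle $\mathcal L$ on $X$, with Fubini--Study form $\omega$. A $1$-form $\xi$ on $U$ defines a vector field $v_\xi$ by $\sigma(\,\cdot\,,v_\xi)=f^*\xi$ outside a subset of codimension two in $X_U$. By normality, $v_\xi$ is a derivation of $\cO_{X_U}$. Contracting it with the cocycle $d\log g_{\alpha\beta}$ of $\mathcal L$, we obtain Matsushita's map \cite{Mat1}
\begin{equation}\label{kappa}
\kappa\colon\Omega_\cB\longrightarrow R^1f_*\cO_\cX .
\end{equation}

Let $B^\circ\subset B_\reg$ be the open set over which $f$ is smooth, and let $\VV$ be the variation of Hodge structure $R^1f_*\QQ$ on $B^\circ$. It is polarized by $Q(\alpha,\beta)=\int\alpha\wedge\beta\wedge\omega^{n-1}$. For $b\in B^\circ$, the map $\kappa\colon T_b^*B\to H^1(X_b,\cO)$ is bijective, as $\mathcal L$ is ample. Contraction with $\sigma$ gives an isomorphism $T_bB\to H^0(X_b,\Omega^1)$, $u\mapsto\beta_u$, and $\beta_u(v_\xi)=\xi(u)$. We set
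\[
\|u\|^2=\int_{X_b}i\,\beta_u\wedge\overline{\beta_u}\wedge\omega^{n-1},
\]
and we write $\|\xi\|_b$ for the dual norm on $T_b^*B$.

\begin{lemma}\label{metric}\leavevmode
\begin{enumerate}
\item If $g$ is a holomorphic map from a disc to $B$ whose image meets $B^\circ$, then $\|g'\|^2$ is locally integrable on the whole disc.
\item In every chart $U$, the function $\log\|\xi\|$ extends to a plurisubharmonic function on $T^*U$. The extension of $\|\cdot\|$ is a seminorm on each fiber, and locally $\|\xi\|\leq C|\xi|$.
\item For every $p\in U$ there is a number $\nu_p<1$ such that, for every nonzero constant covector $\xi$, the Lelong number of $y\mapsto\log\|\xi\|_y$ at $p$ is at most $\nu_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $Z^\circ$ be the pullback of $X$ to $g^{-1}(B^\circ)$, and let $Z$ be its closure in the product of $X$ with the disc. On $Z^\circ$ we have $\sigma=dz\wedge\beta_{g'(z)}$. So the integral of $\|g'\|^2$ is a constant multiple of that of $\sigma\wedge\overline\sigma\wedge\omega^{n-1}$. The latter form is smooth on a resolution of $Z$ which maps to a resolution of $X$, and $Z$ is proper over the disc.

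(ii) The Hodge bundle $f_*\Omega^1_{X/B}$ is Griffiths semipositive over $B^\circ$ \cite{Gr}, so $\log\|\xi\|$ is plurisubharmonic there. Integrating the inequality $|\xi(u)|^2\leq|\beta_u|^2_\omega|v_\xi|^2_\omega$ over $X_b$ against $\omega^n$ gives $\|\xi\|_b\leq C\sup_{X_b}|v_\xi|_\omega$. The function $|v_\xi|_\omega$ is continuous on $X_U$, which is proper over $U$. This gives the local bound, and hence the extension. The extension is an upper limit of norms, so it is a seminorm.

(iii) Denote the Lelong number by $\nu(\xi)$. If $\nu(\xi)\geq1$, then $\|\xi\|_{p+y}\leq C|y|$ for small $y$. Choose a general vector $u$ with $\xi(u)=1$. Along the disc $z\mapsto p+zu$ we get $\|u\|\geq c/|z|$ with $c>0$, contradicting (i). Thus $\nu(\xi)<1$. By the triangle inequality, the sets $\{\nu\geq a\}\cup\{0\}$ are nested linear subspaces, so $\nu$ takes finitely many values.
\end{proof}

The finiteness of areas has two consequences for the monodromy.

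\begin{lemma}\label{irred}
If $B$ is Fano and $\rho(B)=1$, then $\VV$ has no nonzero proper subvariation.
\end{lemma}

\begin{proof}
Such a subvariation and its orthogonal complement give a holomorphic orthogonal splitting $T_{B^\circ}=T_1\oplus T_2$. We first extend the projector $P$ onto $T_1$ to $\cB$. Near a general point of a divisor of $B\setminus B^\circ$, let $u$ be a vector field transverse to the divisor, and let $\xi$ be a $1$-form. Then $|\xi(Pu)|\leq C\|u\|$. By Lemma~\ref{metric}(i), the function $\xi(Pu)$ is square integrable on each integral curve of $u$. Its negative Laurent coefficients therefore vanish, and it extends across the divisor. Transverse fields generate the tangent sheaf, so $P$ extends in codimension one, and then to every chart by Hartogs' theorem.

Thus $T_\cB=T_1\oplus T_2$. As in \cite[Lemma~3.1]{Bea2}, the formula $D_us=P[u,s]$ defines a partial connection on $T_1$ in the directions of $T_2$. So $c_1(T_1)$ comes from $H^1(\cB,T_1^*)$, and $c_1(T_1)^n=0$ because $T_1$ has rank less than $n$. As $\rho(B)=1$, the class $c_1(T_1)$ is numerically trivial. The same holds for $T_2$, which is impossible since $B$ is Fano.
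\end{proof}

\begin{lemma}\label{nonconst}
Let $g\colon\PP^1\to B$ be a nonconstant morphism whose image meets $B^\circ$. Then $g^*\VV$ has nontrivial monodromy.
\end{lemma}

\begin{proof}
Let $\gamma$ be a flat section of $g^*\VV$ on $g^{-1}(B^\circ)$. Its Hodge norm is constant by the theorem of the fixed part \cite[II, Section~4.1]{Del}. By Lemma~\ref{metric}(i), the holomorphic form $Q(\beta_{g'(z)},\gamma)\,dz$ is square integrable. It therefore extends to $\PP^1$ and vanishes. If the monodromy were trivial, this would force $g'=0$.
\end{proof}

\section{Nefness of the tangent bundle}\label{sec:nef}

In this section $f$ is an arbitrary Lagrangian fibration. Let $C$ be a smooth projective curve and $g\colon C\to\cB$ a morphism, whose image may lie in the discriminant. Set
\[
N=g^*T_\cB,\qquad \mu=\mu_{\max}(N^*\oplus\cO_C)\geq0,
\]
where $\mu_{\max}$ is the largest slope of a subbundle. Fix $c_0\in C$ and a point $p$ of a chart lying over $g(c_0)$.

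\begin{lemma}\label{sub}
Every line subbundle $L\subset N^*$ satisfies $\deg L\leq\nu_p\,\mu$.
\end{lemma}

\begin{proof}
\emph{Step} 1. Cover $C$ by finitely many discs $D_\alpha$ on which $g$ lifts to maps $g_\alpha\colon D_\alpha\to U_\alpha$ into charts. Choose compact sets $K_\alpha\subset D_\alpha$ which still cover $C$. We arrange that $c_0\in K_\alpha$ and $g_\alpha(c_0)=p$ for one index $\alpha$. Let $\xi_\alpha\colon D_\alpha\to(\CC^n)^*\setminus\{0\}$ generate $L$. For small $y\in\CC^n$, put
\[
u_\alpha(c,y)=\log\|\xi_\alpha(c)\|_{g_\alpha(c)+y}.
\]
This function is plurisubharmonic in $(c,y)$ by Lemma~\ref{metric}(ii).

Over $D_\alpha\cap D_\beta$, the change of charts sends $g_\alpha(c)+y$ to $g_\beta(c)+\tau_{\alpha\beta}(c,y)$, where $\tau_{\alpha\beta}(c,y)=A_{\alpha\beta}(c)y+O(|y|^2)$ and $(A_{\alpha\beta})$ is the cocycle of $N$. It pulls the constant covector $\xi_\beta(c)$ back to $\lambda_{\alpha\beta}(c)\xi_\alpha(c)+O(|y|)$, where $\xi_\beta=\lambda_{\alpha\beta}\xi_\alpha$ as sections of $L$. The triangle inequality and the bound $\|\xi\|\leq C|\xi|$ give
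\begin{equation}\label{glue}
e^{u_\beta(c,\tau_{\alpha\beta}(c,y))}=|\lambda_{\alpha\beta}(c)|\,e^{u_\alpha(c,y)}+O(|y|),
\end{equation}
locally uniformly in $c$.

\emph{Step} 2. We remove the error term by rescaling. For small $t>0$, let
\[
m(t)=\max_\alpha\ \max\{u_\alpha(c,y): c\in K_\alpha,\ |y|\leq t\}.
\]
This is a convex nondecreasing function of $\log t$. Its slope at $-\infty$ is $\nu=\lim_{t\to0}m(t)/\log t$, and $0\leq\nu\leq\nu_p<1$ by Lemma~\ref{metric}(iii). Hence, as $t\to0$,
\begin{equation}\label{scale}
m(Rt)-m(t)\longrightarrow\nu\log R\quad(R>0),\qquad t\,e^{-m(t)}\longrightarrow0 .
\end{equation}
Put $u_{\alpha,t}(c,y)=u_\alpha(c,ty)-m(t)$. Any compact set $K\subset D_\alpha$ is covered by the $K_\beta$, so \eqref{glue} and \eqref{scale} give
\begin{equation}\label{growth}
\limsup_{t\to0}\ \sup_{c\in K,\ |y|\leq R}u_{\alpha,t}(c,y)\leq\nu\log R+C_K\qquad(R\geq1).
\end{equation}
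Along a sequence $t\to0$, each $u_{\alpha,t}$ therefore tends to a function $v_\alpha$ on $D_\alpha\times\CC^n$. Either $v_\alpha$ is plurisubharmonic and the convergence is in $L^1_{\rm loc}$, or $v_\alpha\equiv-\infty$ and the convergence is locally uniform. By the definition of $m(t)$, the second case does not occur for all $\alpha$.

The maps $t^{-1}\tau_{\alpha\beta}(c,ty)$ converge locally uniformly to $A_{\alpha\beta}(c)y$. Replace $y$ with $ty$ in \eqref{glue}, multiply by $e^{-m(t)}$ and use \eqref{scale}. In the limit,
\begin{equation}\label{exact}
v_\beta(c,A_{\alpha\beta}(c)y)=v_\alpha(c,y)+\log|\lambda_{\alpha\beta}(c)|
\end{equation}
almost everywhere, hence everywhere. As $C$ is connected, no $v_\alpha$ is identically $-\infty$.

\emph{Step} 3. Let $\overline N$ be the projective completion of the total space of $N$, with divisor at infinity $H$ and fiber class $\Phi$. By \eqref{exact}, the $v_\alpha$ are the weights of a semipositive singular metric on the pullback of $L^{-1}$ to $N$. If $z$ is a local equation of $H$, then $v_\alpha+\nu\log|z|$ is bounded above by \eqref{growth}, so it extends plurisubharmonically across $H$. The class $\nu H-(\deg L)\Phi$ thus contains a closed positive current, and it is a limit of effective classes.

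An effective divisor of class $aH-b\Phi$ gives a nonzero map from a line bundle of degree $b$ to $\operatorname{Sym}^a(N^*\oplus\cO_C)$. The maximal slope of this bundle is $a\mu$, so $b\leq a\mu$. It follows that $\deg L\leq\nu\mu\leq\nu_p\mu$.
\end{proof}

\begin{theorem}\label{nef}
For every morphism $g\colon C\to\cB$ from a smooth projective curve, the bundle $g^*T_\cB$ is nef.
\end{theorem}

\begin{proof}
We may take $\nu_p$ rational. Under a finite cover $C'\to C$ of degree $k$, the number $\mu$ is multiplied by $k$, and we can keep the point $p$. By Lemma~\ref{sub}, every line bundle quotient of $N_{C'}$ has degree at least $-k\nu_p\mu$. So the twist of $N$ by a $\QQ$-divisor of degree $\nu_p\mu$ is nef. Its quotient bundles then have nonnegative degree, that is, $\mu_{\max}(N^*)\leq\nu_p\mu$; see \cite[Chapter~6]{Laz}. Hence $\mu\leq\nu_p\mu$. Thus $\mu=0$, and $N$ is nef.
\end{proof}

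\section{Monodromy along minimal teardrops}\label{sec:tear}

In this section and the next we assume the following:
\begin{equation}\label{hyp}
B\text{ is Fano, }\rho(B)=1,\text{ and }B\text{ has no nontrivial quasi-\'etale cover.}
\end{equation}

For $\ell\geq1$, let $\cP_\ell$ be the weighted projective stack with coordinates $s,u$ of weights $1,\ell$. Its marked point $o=(0:1)$ has stabilizer $\mu_\ell$ and ideal sheaf $\cO(-1)$, and its tangent bundle is $\cO(\ell+1)$. A \emph{teardrop} is a nonconstant representable morphism $g\colon\cP_\ell\to\cB$, for some $\ell$. Every Fano orbifold contains a teardrop \cite[Proposition~2.6]{LZ}; see also \cite{CT}. Vector bundles on $\cP_\ell$ split \cite{MT}. Applying Theorem~\ref{nef} to a cover $\PP^1\to\cP_\ell$, we get
\begin{equation}\label{split}
g^*T_\cB=\cO(a_1)\oplus\dots\oplus\cO(a_n),\qquad a_1\geq\dots\geq a_n\geq0 .
\end{equation}
Moreover $a_1\geq\ell+1$, since $dg\neq0$. We call $g$ \emph{ample} if $a_n>0$.

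Let $d$ be the least degree of a teardrop with respect to an ample line bundle on $B$. The one-pointed twisted stable maps to $\cB$ of genus $0$ and degree $d$ form a proper Deligne--Mumford stack, quasi-finite over the stack of stable maps to $B$ \cite[Theorem~1.4.1]{AV}. Fix a connected component $\cM$ of it, and let $\ell$ be the order of the marked point. Denote by $\cU\to\cM$ the universal curve, by $\Sigma\subset\cU$ the marking, and by $e\colon\cU\to\cB$ the universal map.

\begin{lemma}\label{family}
All members of $\cM$ are teardrops, and $\cM$ is smooth. The map $e$ is smooth on $\cU\setminus\Sigma$. Over $B_\reg$ it is smooth and proper, with irreducible fibers.
\end{lemma}

\begin{proof}
A reducible source has at least two end components, and one of them is unmarked. By stability that component is a teardrop, so it carries the whole degree $d$. Any other end component is then contracted and has at most two special points, which is impossible.

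By \eqref{split}, $H^1(g^*T_\cB)=0$, and $g^*T_\cB$ is globally generated away from $o$, and also at $o$ if $\ell=1$. If $\ell>1$, then $e(\Sigma)$ lies over the singular locus of $B$. This proves the assertions on smoothness. The finite part of the Stein factorization of $e$ over $B_\reg$ is then a connected \'etale cover, which is trivial by \eqref{hyp}.
\end{proof}

For a teardrop $g$ meeting $B^\circ$, let $W_g$ be the space of flat sections of $g^*\VV$ on $g^{-1}(B^\circ)$.

\begin{lemma}\label{spread}
Suppose that $g_0\in\cM$ meets $B^\circ$ and is not ample. Then $W_g\neq0$ for all $g$ in an analytic neighborhood of $g_0$.
\end{lemma}

\begin{proof}
Let $Z_g$ be the coarse space of $\cX\times_{\cB,g}\cP_\ell$. These are projective schemes, and they form a proper family over an \'etale neighborhood of $g_0$. Write $Z=Z_{g_0}$.

By assumption, $g_0^*\Omega_\cB$ has a nowhere vanishing section $\xi$. By \eqref{kappa} and base change, $\xi$ defines a section of the first direct image on $\cP_\ell$ of the structure sheaf of $\cX\times_\cB\cP_\ell$. Coherent sheaves on $\cP_\ell$ have no $H^2$, so this section lifts to a class $\eta\in H^1(Z,\cO_Z)$. Let $A\subset Z$ be the fiber over a point of $g_0^{-1}(B^\circ)$. Then $\eta|_A=\kappa(\xi)\neq0$.

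Let $Z_\bullet\to Z$ be a hypercovering by smooth projective varieties. By \cite[III, Section~8]{Del}, the map
\[
H^1(Z,\CC)=H^1(Z_\bullet,\CC)\longrightarrow H^1(Z_\bullet,\cO)=\operatorname{Gr}_F^0H^1(Z,\CC)
\]
is surjective. Choose $\gamma\in H^1(Z,\CC)$ with the same image as $\eta$ in $H^1(Z_\bullet,\cO)$. By functoriality, the $(0,1)$-part of $\gamma|_A$ is $\eta|_A$, so $\gamma|_A\neq0$. By proper base change, $\gamma$ extends to the family $(Z_g)$ over a neighborhood of $g_0$. Its restrictions to the smooth fibers give a nonzero flat section of $g^*\VV\otimes\CC$ for each $g$ near $g_0$.
\end{proof}

\begin{proposition}\label{generic}
Every member of $\cM$ which meets $B^\circ$ is ample.
\end{proposition}

\begin{proof}
Assume the contrary. Over a dense Zariski open subset of $\cM$, the punctured curves $g^{-1}(B^\circ)$ form a topologically locally trivial family $\cU^\circ$. The spaces $W_g$ define a local subsystem $\mathbb W\subset e^*\VV$ on $\cU^\circ$, which is nonzero by Lemma~\ref{spread}. Its stalks are Hodge substructures, by the theorem of the fixed part.

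By Lemma~\ref{family}, the nonempty fibers of $\cU^\circ\to B^\circ$ are connected. Along the fiber over $b$, the stalk of $\mathbb W$ is a locally constant subspace of $\VV_b$, so it is constant. As $e$ is smooth, $\mathbb W$ descends to a subvariation of $\VV$ on a dense Zariski open subset of $B^\circ$, and hence on $B^\circ$. By Lemma~\ref{irred}, $\mathbb W=e^*\VV$. So $\VV$ has trivial monodromy along a general member of $\cM$, contradicting Lemma~\ref{nonconst}.
\end{proof}

\section{Bases of Picard number one}\label{sec:core}

We keep the notation of Section~\ref{sec:tear} and the assumption \eqref{hyp}. Restriction to the marked point defines a morphism $\ev\colon\cM\to\cI$ to a connected component of the rigidified cyclotomic inertia stack of $\cB$ \cite[Sections 3 and 4.4]{AGV}. The stack $\cI$ is smooth. A point $y$ of $\cI$ is a point of $\cB$ together with an embedding of $\mu_\ell$ in its stabilizer; let $\bar y$ be its image in $B$. By \eqref{split}, $H^1(g^*T_\cB(-1))=0$, so $\ev$ is smooth. Its fibers $\cM_y$ are smooth and proper. Put $\cA=\cU\setminus\Sigma$, and let $\cA_y$ be its restriction to $\cM_y$.

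These fibers have a concrete description. Choose a chart $(U,0)$ at $y$ on which $\mu_\ell$ acts diagonally, with weights $w_1,\dots,w_n\in\{1,\dots,\ell\}$. Let $H_y$ be the space of parametrized teardrops $g\colon\cP_\ell\to\cB$ belonging to $\cM$, equipped with a $\mu_\ell$-equivariant lift $\hat g\colon(\CC,0)\to(U,0)$ of the germ at $o$. It is a manifold with tangent space $H^0(g^*T_\cB(-1))$, so
\begin{equation}\label{dim}
\dim_gH_y=\sum_{i=1}^n\lceil a_i/\ell\rceil .
\end{equation}
The group $\Ga\rtimes\CC^*$ of substitutions $(s,u)\mapsto(\lambda s,u+bs^\ell)$ acts on $H_y$ with finite stabilizers, and
\[
\cM_y=[H_y/(\Ga\rtimes\CC^*)],\qquad \cA_y=[H_y/\CC^*].
\]
The map $e\colon\cA_y\to\cB$ is evaluation at $(1:0)$. By \eqref{split}, it is a submersion at $g$ if and only if $g$ is ample.

\begin{lemma}\label{bend}
The fibers of $\cA_y\to B$ over $B\setminus\{\bar y\}$ are finite.
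\end{lemma}

\begin{proof}
This is bend-and-break. Such a fiber is proper. If it is infinite, we obtain a nonconstant map from a smooth projective curve $C$ to $\cM$, a $\PP^1$-bundle $S\to C$ of coarse curves, and a morphism $\psi\colon S\to B$ contracting two disjoint sections $C_0,C_1$. Let $D$ be the pullback of an ample divisor. It is positive on the fibers and orthogonal to both sections. Hence $C_0\equiv C_1$, $C_0^2=0$, and both $D$ and $K_{S/C}\equiv-C_0-C_1$ are numerically proportional to $C_0$.

So $D^2=0$, and $\psi$ factors through a smooth curve $E$ which is finite over $B$. The relative ramification divisor of $S\to C\times E$ is also numerically proportional to $C_0$, so it is contracted to finitely many points of $E$. The fibers of $S$ are thus covers of $E$ of fixed degree, branched over a fixed finite set and marked over a fixed point. They give only finitely many stable maps to $B$, contradicting quasi-finiteness.
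\end{proof}

\begin{proposition}\label{type}
Every member of $\cM$ satisfies $\ell<a_1\leq2\ell$ and $0<a_i\leq\ell$ for $i\geq2$. For every $y$, the map $e\colon\cA_y\to\cB$ is \'etale.
\end{proposition}

\begin{proof}
By Lemma~\ref{bend}, $\dim H_y\leq n+1$. For ample $g$, the sum \eqref{dim} is at least $n+1$, with equality exactly when the stated inequalities hold. Ample members exist by Proposition~\ref{generic}, so all the $\cA_y$ have dimension $n$. It remains to show that every member is ample.

Consider the map $\Psi=(\ev,e)\colon\cA\to\cI\times\cB$ between smooth stacks of the same dimension. Its Jacobian vanishes exactly on the non-ample teardrops. Suppose that its zero divisor has a component $R$. Then $R$ is a union of fibers of $\cA\to\cM$, so $\Psi$ is quasi-finite at a general point of $R$ by Lemma~\ref{bend}. The closure of $\Psi(R)$ is therefore a divisor. By Proposition~\ref{generic} it lies in $\cI\times(\cB\setminus B^\circ)$, so it equals $\cI\times D$ for a prime divisor $D\subset\cB$. As $\Psi$ ramifies along $R$, the divisor $e^*D=\Psi^*(\cI\times D)$ is not reduced. This contradicts the smoothness of $e$ on $\cA$.
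\end{proof}

\begin{theorem}\label{core}
If the base $B$ of a Lagrangian fibration satisfies \eqref{hyp}, then $B\simeq\PP(w_1,\dots,w_n,\ell)$.
\end{theorem}

\begin{proof}
The case $n=1$ is clear, so let $n\geq2$. Fix $y$ and a connected component $H$ of $H_y$. By equivariance, the coordinates of $\hat g$ have the form
\[
\hat g_i(s)=t_is^{w_i}+O(s^{w_i+\ell}).
\]
The map $t=(t_1,\dots,t_n)\colon H\to\CC^n$ is $\Ga$-invariant, and it is $\CC^*$-equivariant for the weights $w_i$. The kernel of $dt$ consists of the sections vanishing to order greater than $\ell$ in $s$. It is thus $H^0(g^*T_\cB(-\ell-1))$, which has dimension one by Proposition~\ref{type}. So $t$ is a submersion with one-dimensional fibers. It omits the value $0$, since the fiber over $0$ would contain a two-dimensional orbit of $\Ga\rtimes\CC^*$.

The group $\Ga$ has no nontrivial finite subgroup, so it acts freely, and $H/\Ga\to\CC^n\setminus\{0\}$ is \'etale. This map is also proper, being a base change of the morphism from a component of $\cM_y$ to the weighted projective stack $\cP(w)=[(\CC^n\setminus\{0\})/\CC^*]$. As $\CC^n\setminus\{0\}$ is simply connected, it is an isomorphism.

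For $\lambda\in\CC^*$ and $b\in\Ga$ we have $\lambda\cdot(b\cdot g)=(\lambda^\ell b)\cdot(\lambda\cdot g)$. Hence $[H/\CC^*]\to\cP(w)$ is a torsor under $\cO(\ell)$. It is trivial because $H^1(\cP(w),\cO(\ell))=0$. The coarse space of $[H/\CC^*]$ is therefore $P\setminus\{v\}$, where $P=\PP(w_1,\dots,w_n,\ell)$ and $v=(0:\dots:0:1)$.

Let $\epsilon\colon P\setminus\{v\}\to B$ be induced by $e$. For an open neighborhood $V$ of $\bar y$, the set $\epsilon^{-1}(B\setminus V)$ is compact: the universal curve over $\cM_y$ is proper, and its marking maps to $\bar y$. So $\epsilon$ extends continuously by $\epsilon(v)=\bar y$, and the extension is a morphism by normality. It is finite and surjective because $\rho(P)=1$, and it is \'etale over $B_\reg\setminus\{\bar y\}$ by Proposition~\ref{type}. By \eqref{hyp} it is an isomorphism.
\end{proof}

\section{Crystallographic groups and the general case}\label{sec:general}

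We call a nontrivial automorphism of finite order a \emph{reflection} if it fixes a divisor pointwise.

\begin{lemma}\label{nocover}
Let $Y$ be $\CC^n$ or a normal projective variety with simply connected smooth locus. Let $N$ be a group generated by reflections, acting properly discontinuously on $Y$ with projective quotient. Then $Y/N$ has no nontrivial quasi-\'etale cover.
\end{lemma}

\begin{proof}
The normalized pullback of a quasi-\'etale cover to $Y$ splits, by purity of the branch locus. So the cover is $Y/N'$ for a subgroup $N'\subset N$. It is unramified in codimension one only if $N'$ contains all the reflections of $N$.
\end{proof}

We first recover the theorem of Rains.

\begin{corollary}\label{BS}
If $\Gamma$ is an irreducible complex crystallographic reflection group, then $\CC^n/\Gamma$ is a weighted projective space.
\end{corollary}

\begin{proof}
Let $\Lambda$ be the translation lattice, $A=\CC^n/\Lambda$ and $G=\Gamma/\Lambda$. The torus $A$ is generated by the elliptic curves $(1-dr)A$, where $r$ runs over the reflections, so it is an abelian variety. Let $G$ act on the conjugate abelian variety $\overline A$ by its linear parts. An invariant Hermitian form is a perfect bilinear pairing between the tangent spaces of $A$ and $\overline A$. It defines a $G$-invariant symplectic form on $A\times\overline A$, for which $(A\times\overline A)/G\to A/G$ is a Lagrangian fibration.

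By irreducibility the invariant Hermitian form is unique up to a scalar, so $\rho(A/G)=1$. The pullback of $-K_{A/G}$ to $A$ is the ramification divisor, which is effective and nonzero, so $A/G$ is Fano. Lemma~\ref{nocover} and Theorem~\ref{core} now apply.
\end{proof}

Let $f\colon X\to B$ again be an arbitrary Lagrangian fibration.

\begin{lemma}\label{product}
There is a Galois quasi-\'etale cover $X'=A\times X_1\times\dots\times X_k\to X$, with $A$ abelian and the $X_j$ irreducible symplectic, having the following properties.
\begin{enumerate}
\item The Galois group respects the product decomposition, up to permuting the $X_j$.
\item The Stein factorization of $X'\to B$ is the product of a quotient map of abelian varieties $A\to A'$ and of Lagrangian fibrations $X_j\to B_j$.
\item Each $B_j$ is a weighted projective space with simply connected smooth locus.
\end{enumerate}
\end{lemma}

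\begin{proof}
By the decomposition theorem \cite[Theorem~1.5]{HP}, some quasi-\'etale cover of $X$ is a product of an abelian variety, irreducible symplectic varieties and Calabi--Yau varieties of dimension at least three. The last kind is excluded by the nondegeneracy of $\sigma$. This cover corresponds to a subgroup $\Pi_0\times\dots\times\Pi_k$ of finite index in $\Pi=\pi_1(X_\reg)$, where $\Pi_0$ belongs to the abelian factor.

Let $N$ be the normal core of this subgroup, and put $N_j=N\cap\Pi_j$. The cover $X_N$ is dominated by the product cover attached to $\prod N_j$. So its reflexive $1$-forms come from the abelian factor, and its reflexive $2$-forms are sums of forms on the factors. Consider the splitting $T_0\oplus\dots\oplus T_k$ of its tangent sheaf. The sum $T_1\oplus\dots\oplus T_k$ is the common kernel of the $1$-forms, and $T_0$ is its $\sigma$-orthogonal. The $T_j$ with $j\geq1$ are the common eigenspaces on this kernel of the endomorphisms $\sigma^{-1}\tau$, where $\tau$ runs over the $2$-forms. Hence $\Pi/N$ fixes $T_0$ and permutes the other $T_j$. As $N_j$ is the image of the fundamental group of a general leaf of $T_j$, the subgroup $\prod N_j$ is normal in $\Pi$. The corresponding cover satisfies (i).

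Since $H^1(X_j,\cO)=0$, the pullback to $X'$ of a very ample line bundle on $B$ is an exterior product of line bundles on the factors. So the Stein factorization is a product of fibrations. Their general fibers are isotropic and have total dimension $n$, so each fibration is Lagrangian. This gives (ii).

By Theorem~\ref{basic} each $B_j$ is Fano, so $\pi_1((B_j)_\reg)$ is finite \cite[Theorem~2]{Br}. Replace $B_j$ with its universal quasi-\'etale cover, and $X_j$ with the induced cover. The Galois group permutes the fibrations $X_j\to B_j$, so the new product is still Galois over $X$. Now $B_j$ satisfies \eqref{hyp} by Theorem~\ref{basic}, and Theorem~\ref{core} gives (iii).
\end{proof}

The finite map $A'\times\prod B_j\to B$ may ramify along divisors. A second application of Theorem~\ref{core} removes this ramification.

\begin{theorem}\label{main}
The base of a Lagrangian fibration $f\colon X\to B$ of a projective symplectic variety is isomorphic to $(T\times\PP_1\times\dots\times\PP_r)/F$, with $T$ an abelian variety, $\PP_i$ weighted projective spaces and $F$ a finite group acting freely in codimension one. If $X$ is irreducible symplectic, then $T$ is a point and $r=1$. If in addition $\pi_1(X_\reg)=1$, then $F=1$.
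\end{theorem}

\begin{proof}
In the notation of Lemma~\ref{product}, write $A'=\CC^m/\Lambda$ and $P=\prod B_j$. Then $B=(\CC^m\times P)/\Gamma$, where $\Gamma$ acts faithfully, respects the two factors, and contains $\Lambda$ as a normal subgroup of finite index. A reflection in $\Gamma$ acts trivially on one of the two factors. So the normal subgroup generated by the reflections is a product $N'\times N''$, with $N'$ acting on $\CC^m$ and $N''$ on $P$.

Fix an invariant Hermitian form on $\CC^m$. Partition the root lines of the reflections in $N'$ into the connected components of the relation of non-orthogonality. This gives an orthogonal decomposition $\CC^m=V_0\oplus V_1\oplus\dots\oplus V_q$, where $V_0$ is orthogonal to all roots, and $N'=\prod_{i\geq1}N_i'$, where $N_i'$ is an irreducible reflection group acting on $V_i$ alone. For a reflection $\rho\in N'$, the commutators $[\Lambda,\rho]\subset N'$ form a lattice of translations in the root line of $\rho$. So each $N_i'$ is crystallographic, and $V_i/N_i'$ is a weighted projective space by Corollary~\ref{BS}. Moreover $\Lambda_0=\Lambda\cap V_0$ is a lattice in $V_0$, since $V_0$ is the fixed space of a finite linear group preserving $\Lambda$. Put $T=V_0/\Lambda_0$.

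For each orbit $I$ of $N''$ on the set of factors of $P$, put $P_I=\prod_{j\in I}B_j$. A reflection in $N''$ acts nontrivially on just one $P_I$. So $N''=\prod N_I$, where $N_I$ is a finite group generated by reflections of $P_I$ and transitive on $I$. The quotient $P_I/N_I$ has Picard number one. It is Fano, because the pullback of its anticanonical class is $-K_{P_I}$ plus an effective divisor. By Lemma~\ref{nocover} it satisfies \eqref{hyp}. The preimage of $N_I$ in the Galois group of $X'\to X$ acts symplectically on $\prod_{j\in I}X_j$, and the quotient has a Lagrangian fibration over $P_I/N_I$. By Theorem~\ref{core}, $P_I/N_I$ is a weighted projective space.

The subgroup $\Lambda_0\times N'\times N''$ is normal of finite index in $\Gamma$ and contains every reflection. The quotient group $F$ therefore acts freely in codimension one on
\[
T\times\prod_i V_i/N_i'\times\prod_I P_I/N_I ,
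\]
with quotient $B$. This proves the first assertion.

This cover of $B$ is the base of a Lagrangian fibration of a quasi-\'etale cover of $X$ of degree $|F|$. If $X$ is irreducible symplectic, it is Fano of Picard number one by Theorem~\ref{basic}, so $T$ is a point and $r=1$. If $\pi_1(X_\reg)=1$, the cover of $X$ is trivial, so $F=1$.
\end{proof}

\section{Relation to Klein's group and to the smooth case}\label{sec:examples}

Once the base is known to be a weighted projective space, its weights can often be read from the singularities. For the Jacobian of Klein's quartic modulo the group of order $336$, the singular locus consists of a point of type $\frac17(1,2,4)$ and a curve with isotropy $\mu_2$, containing one point with isotropy $\mu_4$ \cite[Theorem~4.3]{MM1}. So the weights lie in $\{1,2,4,7\}$, the values $7$ and $4$ occur once each, and exactly two weights are even. Corollary~\ref{BS} thus gives $\PP(1,2,4,7)$, the main theorem of \cite{MM2}.

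\begin{remark}\label{237}
Klein's simple group $H$ also gives a base which is not a crystallographic quotient. It acts on the K3 double plane branched along the Hessian sextic of Klein's quartic, and hence on the Beauville--Mukai system $M\to\PP^2$ of the curves lying over lines. The action is symplectic because $H$ is perfect. The reflection group $\{\pm1\}\times H$ has degrees $4,6,14$, so the base of $M/H$ is $\PP^2/H=\PP(2,3,7)$. This surface has a local group of order $7$. It is not of the form $\CC^2/\Gamma$, as $\mathrm{GL}_4(\ZZ)$ has no element of that order.
\end{remark}

\begin{remark}\label{nontoric}
The quotient by $F$ need not be toric. Let $E$ be an elliptic curve and $A=\{x\in E^3:x_1+x_2+x_3=0\}$, so that $A/S_3=\PP^2$. The diagonal translations by $F=E[3]$ act on $\PP^2$ through the Heisenberg representation. Each of the four subgroups of order $3$ has three fixed points, which form one orbit. So $\PP^2/F$ has four singular points, whereas a toric surface of Picard number one has at most three.

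The crystallographic group of $A/(S_3\times F)$ is commensurable with the reflection group of $A/S_3$ and has the same linear part. Thus \cite[Conjecture~7.4]{MM2}, which predicts a toric quotient of Picard number one in this situation, does not hold as stated.
\end{remark}

\begin{remark}
If $X$ is a projective irreducible symplectic manifold, Theorem~\ref{main} also recovers the result of \cite{OAI}. Indeed, $\cX=X$ by purity, and $\cB$ is a weighted projective stack with weights $w_0,\dots,w_n$. By Matsushita's theorem \cite{Mat1}, in the local form of \cite{Schn}, $R^if_*\cO_X\simeq\Omega^i_\cB$. A general diagonal vector field on $\cB$ vanishes only at the vertices, and its Koszul complex gives
\[
\chi(X,f^*\cO(k))=\sum_i(-1)^i\chi(\cB,\Omega^i_\cB(k))=\#\{j: w_j\text{ divides }k\}.
\]
The left side is a polynomial in $k$. Being bounded, it is constant, so all the weights equal $1$.
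\end{remark}

In the crystallographic case the weights are tabulated in \cite{Ra}. Remark~\ref{237} shows that the list for Lagrangian fibrations is longer, and our proof does not determine it.

\begin{question}
Which weighted projective spaces of dimension $n$ are bases of Lagrangian fibrations?
\end{question}

\end{document}
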